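\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Mt}{\widetilde{\mathcal{M}}}
\newcommand{\GLp}{\GL^+(2,\RR)}

\newtheorem{thm}{Theorem}
\newtheorem{thmintro}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}

\title{Finiteness of congruence Veech groups\\ in every genus}
\author{Claude}
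\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Veech group of a reduced origami has finite index in $\SL(2,\ZZ)$. We prove that if it is a congruence group, then the origami covers a torus with a degree bounded in terms of the genus alone. In particular, in each genus only finitely many primitive origamis have a congruence Veech group. This extends to all strata the finiteness proved by Hubert and Leli\`evre for $\HHH_2(2)$. The proof needs no classification of the $\SL(2,\ZZ)$-orbits.
\end{abstract}

\section{Introduction}

A \emph{translation surface} is obtained by gluing Euclidean polygons along parallel sides. The surfaces with given cone angles form a \emph{stratum}, and $\SL(2,\RR)$ acts on it by deforming the polygons. Eskin, Mirzakhani and Mohammadi proved that all orbit closures of this action are linear manifolds \cite{EM,EMM}. Much less is known about the stabilisers, the \emph{Veech groups} $\Gamma(X)$. This is so even for \emph{origamis}, the surfaces tiled by unit squares. An origami is \emph{reduced} if the holonomy vectors of its saddle connections generate $\ZZ^2$, and we call it \emph{primitive} if already those of its closed curves do. The Veech group of a reduced origami has finite index in $\SL(2,\ZZ)$, and one would like to know which groups arise in this way.

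If the genus is allowed to vary, very many do. Schmith\"usen realised almost all congruence groups of prime level \cite{Sch}. Ellenberg and McReynolds realised all finite index subgroups of $\Gamma(2)$ containing $-I$ \cite{EMc}. In a fixed stratum, however, Veech groups are hard to control, because their determination amounts to understanding the $\SL(2,\ZZ)$-orbits of origamis.

The first arithmetic question about such a group is whether it is a \emph{congruence group}, that is, whether it contains a principal congruence group $\Gamma(N)$. For the stratum $\HHH_2(2)$, where the orbits are classified, Hubert and Leli\`evre answered it: among reduced origamis, only those with three squares have a congruence Veech group \cite{HL}. Weitze-Schmith\"usen showed that the Veech groups in this stratum are, up to index three, \emph{totally non congruence groups}, meaning that they map onto every $\SL(2,\ZZ/N\ZZ)$ \cite{WS}. Schlage-Puchta and Weitze-Schmith\"usen constructed infinitely many origamis with a totally non congruence Veech group in every stratum \cite{SW}. Their result leaves open how many origamis in a stratum do have a congruence Veech group. There can be infinitely many, as a family of Herrlich and Schmith\"usen in genus three shows \cite{HS}. The members of that family are double covers of tori.

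In this article we prove that, in every genus, all infinite families are of this kind: they consist of torus covers of bounded degree.

Let $\Lambda$ be the lattice of holonomy vectors of the closed curves on an origami $X$. Then $X$ is a branched cover of $\RR^2/\Lambda$, and we call the degree of this cover the \emph{degree} $d(X)$. After applying a rational matrix we may assume $\Lambda=\ZZ^2$, and we then call $X$ \emph{normalised}. The \emph{torsion order} $t(X)$ is the common denominator of the holonomy vectors of its saddle connections. The \emph{level} $\ell(X)$ is the least common multiple of the cusp widths of $\pm\Gamma(X)$. We say that a surface \emph{carries} a pair of vectors $(c,v)$ with $\det(c,v)>0$ if it has a cylinder whose core curve has holonomy $c$ and which contains a saddle connection with holonomy $v$ joining its two boundary components. We write $\nu_p$ for the $p$-adic valuation.

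Our starting point is the following criterion.

\begin{thmintro}
Let $X$ be a normalised origami and $p$ a prime with $\nu_p(\ell(X))>\nu_p(t(X))$. Suppose that every surface in the orbit $\SL(2,\ZZ)\cdot X$ carries pairs $(c_1,v_1),\dots,(c_s,v_s)$ such that:
\begin{itemize}
\item[A)] each $c_i$ is congruent modulo $p$ to a non-zero horizontal vector;
\item[B)] fewer than $p$ surfaces in the orbit carry all of these pairs.
\end{itemize}
Then $\pm\Gamma(X)$ is not a congruence group.
\end{thmintro}

As in \cite{HL,WS,SW}, the proof rests on parabolic elements. The difference is that we need not compute any cylinder decomposition. The cylinders in A) only have to be parallel \emph{modulo $p$}. This is a combination of an open condition and a congruence condition, so it can be achieved with the help of \cite{EMM} and strong approximation. The same tools give the hypothesis on the level.

\begin{thmintro}
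For every $g\geq2$ there is a number $p_0(g)$ with the following property. If $p>p_0(g)$ is prime and $k\geq1$, then every normalised origami $X$ of genus $g$ and sufficiently large degree satisfies $\nu_p(\ell(X))\geq\nu_p(t(X))+k$.
\end{thmintro}

For B) we show that a suitable system of cylinders determines a surface in an orbit closure up to a number of possibilities which does not depend on $p$. Together these steps yield our main result.

\begin{thmintro}
For every $g\geq2$ there is a number $D(g)$ such that every origami $X$ of genus $g$ for which $\pm\Gamma(X)$ is a congruence group has degree at most $D(g)$. In particular, only finitely many primitive origamis of genus $g$ have a congruence Veech group.
\end{thmintro}

No genericity is assumed, so the theorem includes the origamis in hyperelliptic loci, Prym loci and all other orbit closures. For reduced origamis the bound on the degree cannot be improved to finiteness in any genus (Example~\ref{ex:double}). Our constant $D(g)$ is not effective. We do not determine which covers of bounded degree have a congruence Veech group, and we do not claim that the Veech groups in large degree are totally non congruence groups.

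\section{Preliminaries}

We fix the notation and state the results that we use without proof. Unless stated otherwise, translation surfaces are closed, connected and of genus $g\geq2$, and only their singularities are marked. Marking further points can only make the Veech group smaller, so Theorem~\ref{thm:main} also holds with that convention.

\medskip
\noindent\textbf{Normalised origamis and the level.}
A normalised origami is the same thing as a translation surface whose absolute periods generate $\ZZ^2$ and whose relative periods lie in $\QQ^2$. Its area equals its degree, and its Veech group has finite index in $\SL(2,\ZZ)$. Normalising conjugates the Veech group by a rational matrix, which does not affect the property of containing some $\Gamma(N)$. The group $\SL(2,\ZZ)$ acts on normalised origamis and preserves $d$, $t$ and $\ell$.

For a primitive vector $\xi\in\ZZ^2$ put
\[
T_\xi(u)=u+\det(\xi,u)\,\xi .
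\]
These matrices are the conjugates of $T=T_{e_1}=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The level $\ell=\ell(X)$ is the least positive integer such that $T_\xi^\ell\in\pm\Gamma(X)$ for all $\xi$. By Wohlfahrt's theorem \cite{Woh}, if $\pm\Gamma(X)$ is a congruence group, then it contains $\Gamma(\ell)$.

\medskip
\noindent\textbf{Orbit closures.}
Fix a stratum and a reference surface $S$ with set of singularities $\Sigma$. On the Teichm\"uller space of marked surfaces of this stratum, the two coordinates of the holonomy define the \emph{period map}
\[
X\longmapsto (x,y)\in H^1(S,\Sigma;\RR)^2 .
\]
It is a local homeomorphism. The mapping class group of $(S,\Sigma)$ acts on the Teichm\"uller space and commutes with $\GLp$. We write $\bar u$ for the image of $u\in H^1(S,\Sigma;\RR)$ in $H^1(S;\RR)$. The area of $X$ is the intersection number $\langle\bar x,\bar y\rangle$.

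By an \emph{orbit closure} we mean the closure $\MM$ of a $\GLp$-orbit in the stratum. By \cite{EM,EMM}, its preimage in the Teichm\"uller space is a locally finite union of \emph{sheets}, which the mapping class group permutes transitively (see \cite{SSWY} for this formulation). Each sheet is a connected component of the set of marked surfaces with periods in $V^2$, for some subspace $V\subseteq H^1(S,\Sigma;\RR)$. Two different sheets meet in a nowhere dense subset of each.

We fix a sheet $\Mt$ and its subspace $V$. A \emph{lift} of a surface in $\MM$ always means a lift to $\Mt$. Let $\Pi$ be the stabiliser of $\Mt$ in the mapping class group. By local finiteness, the map $\Mt/\Pi'\to\MM$ is proper and surjective for each subgroup $\Pi'$ of finite index in $\Pi$.

Let $W$ be the image of $V$ in $H^1(S;\RR)$ and let $R$ be the kernel of $V\to W$. The space $W$ is symplectic \cite{AEM}, and $r=\frac12\dim W$ is the \emph{rank} of $\MM$. If $\MM$ contains an origami, then $V$ is defined over $\QQ$ \cite{Wr1}; we then call $\MM$ \emph{arithmetic}. Relative homology classes are regarded as linear forms on $V$.

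\begin{enumerate}
\item[(F1)] Every closed $\GLp$-invariant subset of a stratum is a finite union of orbit closures \cite{EMM}. An orbit closure properly contained in another one has smaller dimension.

\item[(F2)] Each stratum contains only finitely many orbit closures of rank at least two \cite[Theorem~1.5]{EFW}.

\item[(F3)] Let $G\cong\Sp(W)\ltimes\Hom(W,R)$ be the group of automorphisms of $V$ which are trivial on $R$ and symplectic on $W$. Let $\Pi_0\leq\Pi$ be the finite index subgroup that fixes $\Sigma$ pointwise. Then the image of $\Pi_0$ in $G$ is Zariski dense \cite[Corollary~1.7]{Fil}, \cite[Section~4]{EFW}.

\item[(F4)] $\MM$ contains a horizontally periodic surface with the following two properties \cite[Section~8]{Wr2}, \cite[Lemma~7.10]{AW}. The core curves $\gamma_i$ of its horizontal cylinders span a subspace of $V^*$ of dimension $r$. Every $u\in V$ that vanishes on all $\gamma_i$ is a linear combination of the classes $\gamma_i^\vee$, where $\gamma_i^\vee$ is given by the intersection number with $\gamma_i$.

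\item[(F5)] Let $Y_n\in\MM$ have bounded area. Then a subsequence converges to a translation surface $Y$ of finite area with finitely many marked points, possibly disconnected or empty. Convergence means that the complements of shrinking neighbourhoods of the marked points embed into $Y_n$, that the translation structures converge under these embeddings, and that the injectivity radius tends to zero uniformly on the rest of $Y_n$. Here the injectivity radius is at most the distance to the singularities. Collapsing the rest maps the relative homology of $Y_n$ onto that of $Y$, and the kernel consists of the \emph{vanishing cycles}. For large $n$ and a suitable lift of $Y_n$, the pullback of the periods of $Y$ lies in $(V')^2$, where $V'\subseteq V$ is the annihilator of the vanishing cycles. See \cite{MW} and \cite[Section~2 and Theorem~1.2]{CW}.
\end{enumerate}

\section{A criterion for being a non congruence group}

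If a surface $X$ carries $(c,v)$, then it also carries $(c,v+jc)$ for all $j\in\ZZ$, and it carries $(-c,-v)$. In particular $X$ and $-X$ carry the same pairs. We first record how parabolic elements act on them.

\begin{lem}\label{lem:twist}
Let $X$ be a normalised origami of genus $g$ that carries $(c,v)$. Write $c=w\xi$ with $w\in\NN$ and $\xi$ primitive, and put
\[
m=\frac{\det(\xi,v)}{w}=\frac{\det(c,v)}{w^2}.
\]
\begin{itemize}
\item[i)] If $K\in\ZZ$ and $Km\in\ZZ$, then $T_\xi^K X$ carries $(c,v)$.
\item[ii)] For every prime $p>4g$ we have $\nu_p(\ell(X))\geq-\nu_p(m)$.
\end{itemize}
\end{lem}

\begin{proof}
We have $T_\xi^Kc=c$ and $T_\xi^Kv=v+Kmc$, which gives i).

For ii) put $\ell=\ell(X)$ and take an affine homeomorphism of $X$ with derivative $T_\xi^{2\ell}$. It permutes the saddle connections in direction $\xi$, of which there are at most $4g-4$. Its $(4g)!$-th power fixes them pointwise, so it acts on our cylinder as a power of the Dehn twist. Hence $2\cdot(4g)!\cdot\ell m$ is an integer.
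\end{proof}

The idea behind the criterion is that the cyclic group generated by $T_\xi^{\ell/p}$ modulo $\ell$ depends only on the direction of $\xi$ modulo $p$. If the Veech group is a congruence group, the same surfaces are therefore obtained by twisting in many different directions.

\begin{thm}\label{thm:criterion}
Let $X$ be a normalised origami and $p$ a prime with $\nu_p(\ell(X))>\nu_p(t(X))$. Suppose that every surface in the orbit $\SL(2,\ZZ)\cdot X$ carries pairs $(c_1,v_1),\dots,(c_s,v_s)$ such that:
\begin{itemize}
\item[A)] each $c_i$ is congruent modulo $p$ to a non-zero horizontal vector;
\item[B)] fewer than $p$ surfaces in the orbit carry all of these pairs.
\end{itemize}
Then $\pm\Gamma(X)$ is not a congruence group.
\end{thm}

\begin{proof}
Write $\ell=\ell(X)$ and $t=t(X)$, and assume that $\pm\Gamma(X)$ is a congruence group. Since $\ell$ is minimal, some conjugate of $T^{\ell/p}$ does not belong to $\pm\Gamma(X)$. After replacing $X$ by another surface in its orbit, we may assume $T^{\ell/p}\notin\pm\Gamma(X)$. As $T^\ell\in\pm\Gamma(X)$ and $p$ is prime, the surfaces
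\[
X_j=T^{j\ell/p}X,\qquad j=0,\dots,p-1,
\]
are pairwise distinct. We show that each $X_j$ carries every pair $(c,v)$ which is carried by $X$ and satisfies A). This contradicts B).

Let $w$, $\xi$ and $m$ be as in Lemma~\ref{lem:twist}. By A), the prime $p$ does not divide $w$, and $\xi\equiv be_1$ modulo $p$ for some $b$ prime to $p$. Thus $T_\xi-I\equiv b^2(T-I)$ modulo $p$. Since $T_\xi^K=I+K(T_\xi-I)$, it follows that
\begin{equation}\label{eq:same}
T_\xi^{a\ell/p}\equiv T^{ab^2\ell/p}\pmod\ell\qquad\text{for all }a\in\ZZ.
\end{equation}
Choose $a$ such that $ab^2\equiv j$ modulo $p$ and such that $a$ is divisible by the prime-to-$p$ part of $wt$. By \eqref{eq:same} and Wohlfahrt's theorem we have $T_\xi^{a\ell/p}X=\pm X_j$.

On the other hand, $wtm$ is an integer and $\nu_p(\ell/p)\geq\nu_p(t)=\nu_p(wt)$. Hence $(a\ell/p)\,m$ is an integer, and $X_j$ carries $(c,v)$ by Lemma~\ref{lem:twist}~i).
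\end{proof}

The following example, of the same kind as the one in \cite{HS}, shows that every genus has infinitely many reduced origamis with a congruence Veech group.

\begin{ex}\label{ex:double}
Let $P_1,\dots,P_{2g-2}$ be distinct $t$-torsion points of $\RR^2/\ZZ^2$ with $P_1=0$ and $P_2=(1/t,0)$. Give the torus a translation invariant complex structure. The double covers branched exactly over the $P_i$ correspond to the square roots of the divisor class of $\sum P_i$, hence to the four points $Q$ with $2Q=\sum P_i$ in the group law. By continuity, the topological cover attached to $Q$ does not depend on the complex structure. So every matrix in $\SL(2,\ZZ)$ which fixes $Q$ and all $P_i$ lifts to the cover.

We obtain normalised origamis of genus $g$, degree $2$ and torsion order $t$ whose Veech groups contain $\Gamma(2t)$. The corresponding reduced origamis have at least $2t$ squares.
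\end{ex}

\section{Rigid systems of cylinders}\label{sec:rigid}

In this section $\MM$ is an arithmetic orbit closure of rank $r$. We construct the cylinders that will satisfy condition B).

\begin{lem}\label{lem:reference}
There are a surface $X_*\in\Mt$, a neighbourhood $U_*$ of $X_*$ in $\Mt$, classes $\gamma_1,\dots,\gamma_s\in H_1(S;\ZZ)$ with $s\leq3g-3$, and classes $\beta_1,\dots,\beta_s\in H_1(S,\Sigma;\ZZ)$, such that the following hold.
\begin{itemize}
\item[i)] Every $X\in\GLp\cdot U_*$ carries the pairs $(\hol_X(\gamma_i),\hol_X(\beta_i))$.
\item[ii)] The $\gamma_i$ span a subspace of $V^*$ of dimension $r$. The $\gamma_i$ and $\beta_i$ together span $V^*$.
\item[iii)] The holonomy vectors of the $\gamma_i$ and $\beta_i$ on $X_*$ span a $\QQ$-vector space of dimension $\dim V$.
\end{itemize}
\end{lem}

\begin{proof}
Start with a lift of the surface in (F4), and let $\gamma_1,\dots,\gamma_s$ be its horizontal core curves. They remain disjoint core curves of cylinders on all nearby surfaces. Choose a nearby $X_*\in\Mt$ on which any two linearly independent elements of $V^*_\QQ$ have linearly independent holonomy vectors over $\RR$. This excludes only countably many proper algebraic subsets. In particular the holonomy map $V_\QQ^*\to\RR^2$ of $X_*$ is injective.

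Let $C_i$ be the cylinder on $X_*$ with core curve $\gamma_i$, and let $\beta_i$ be a saddle connection crossing $C_i$, oriented so that the determinant is positive. By the choice of $X_*$, the saddle connections on the boundary of $C_i$ are proportional to $\gamma_i$ in $V^*$. They therefore stay parallel to $\gamma_i$ near $X_*$. So $C_i$ persists together with $\beta_i$ on a neighbourhood $U_*$, and hence on $\GLp\cdot U_*$. This proves i).

Suppose that $u\in V$ vanishes on all $\gamma_i$ and $\beta_i$. By (F4) we have $u=\sum a_i\gamma_i^\vee$. The saddle connection $\beta_i$ crosses $\gamma_i$ once. It does not meet the other core curves, since a closed geodesic entering $C_i$ transversally would cross $\gamma_i$. Hence $a_i=\pm u(\beta_i)=0$. This proves ii), and iii) follows from ii) and the injectivity above.
\end{proof}

We keep these data fixed for each $\MM$. The next lemma will prevent surfaces that share these cylinders from degenerating.

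\begin{lem}\label{lem:degenerate}
Let $Y_n\in\MM$ have bounded area and contain saddle connections whose lengths tend to zero. Suppose that $Y_n$ carries pairs $(c_{i,n},v_{i,n})$, $1\leq i\leq s$, which converge to pairs $(c_i,v_i)$ with $\det(c_i,v_i)>0$. Then the $c_i$ and $v_i$ span a $\QQ$-vector space of dimension less than $\dim V$.
\end{lem}

\begin{proof}
Pass to a limit $Y$ as in (F5). In the $i$-th cylinder, the points at distance at least $\varepsilon$ from the boundary have injectivity radius bounded away from zero, so they survive in the limit. Letting $\varepsilon$ tend to zero, we obtain a cylinder in $Y$ with core holonomy $c_i$ that is crossed by a segment with holonomy $v_i$. The ends of this segment are limits of singularities, hence marked points. So $c_i$ and $v_i$ are relative periods of $Y$.

For large $n$ the short saddle connection of $Y_n$ is a vanishing cycle. Its holonomy is non-zero, so it does not vanish on $V$. Thus the space $V'$ in (F5) is a proper subspace of $V$, and it is defined over $\QQ$. All relative periods of $Y$ lie in the image of a $\QQ$-linear map $(V'_\QQ)^*\to\RR^2$, and the claim follows.
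\end{proof}

For $X\in U_*$ let $\mathcal Y(X)$ be the set of all surfaces in $\MM$ which have the same area as $X$ and carry the $s$ pairs $(\hol_X(\gamma_i),\hol_X(\beta_i))$.

\begin{prop}\label{prop:rigid}
There are an open neighbourhood $U\subseteq U_*$ of $X_*$ and a number $B$ such that $|\mathcal Y(X)|\leq B$ for all $X\in U$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:degenerate} and Lemma~\ref{lem:reference}~iii), there is an $\varepsilon>0$ such that, for $X$ close enough to $X_*$, no surface in $\mathcal Y(X)$ has a saddle connection shorter than $\varepsilon$. These surfaces thus lie in a fixed compact subset of $\MM$, and they have lifts in a fixed compact set $Q\subseteq\Mt$.

If the proposition fails, there are $X_n\to X_*$ with $|\mathcal Y(X_n)|\to\infty$. For each surface in $\mathcal Y(X_n)$ choose a lift in $Q$, and record the classes $\gamma_i',\beta_i'\in H_1(S,\Sigma;\ZZ)$ of core curves and saddle connections realising the $s$ pairs. These classes are represented by paths of bounded length on surfaces in $Q$. So there are only finitely many possibilities for them.

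By the pigeonhole principle and the compactness of $Q$ we find, along a subsequence, lifts $Y_n\neq Y_n'$ of elements of $\mathcal Y(X_n)$ with the following properties. They have the same classes $\gamma_i',\beta_i'$, these classes do not depend on $n$, and $Y_n$ and $Y_n'$ converge to the same point $Y\in Q$.

The holonomy vectors of the $\gamma_i',\beta_i'$ on $Y$ are those of the $\gamma_i,\beta_i$ on $X_*$. They span a $\QQ$-vector space of dimension $\dim V$, so the $\gamma_i',\beta_i'$ span $V^*$. Since these classes have the same holonomy on $Y_n$ and on $Y_n'$, the two marked surfaces have the same periods. But the period map is injective near $Y$. Hence $Y_n=Y_n'$ for large $n$, a contradiction.
\end{proof}

\section{Prescribing the holonomy modulo prime powers}

Again $\MM$ is an arithmetic orbit closure. We show that on most origamis in $\MM$ the cylinders of Section~\ref{sec:rigid} can be found with prescribed holonomy modulo $p^k$. For this we need density in finite covers of $\MM$. The first lemma is a topological form of Hopf's argument, which Masur and Veech used to prove ergodicity on the components of strata.

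\begin{lem}\label{lem:hopf}
Let $\Pi'$ have finite index in $\Pi$, and put $H=\GLp\times\Pi'$. A closed $H$-invariant subset $Z\subseteq\Mt$ with non-empty interior is equal to $\Mt$.
\end{lem}

\begin{proof}
Call $a\in\Mt$ \emph{hyperbolic} if $\varphi a=\diag(\lambda,\lambda^{-1})\,a$ for some $\varphi\in\Pi'$ and $\lambda>1$. We claim that hyperbolic points are dense. The points with rational periods are dense in $\Mt$, and their Veech groups are lattices. The affine group of such a point permutes the finitely many sheets through it, so a subgroup of finite index lies in $\Pi'$. In a lattice, the pairs of eigendirections of hyperbolic elements are dense among all pairs of directions. Hence hyperbolic points are dense in the $\GLp$-orbit of each rational point, which proves the claim.

A \emph{box} is an open subset of $\Mt$ which the period map sends homeomorphically onto a product of two convex open subsets of $V$. We identify the points of a box with their periods. Let $a=(x,y)$ be a hyperbolic point in a box. We show:
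\begin{equation}\label{eq:stable}
\text{if $e=(x',y)$ or $e=(x,y')$ lies in the box, then $a\in\overline{He}$.}
\end{equation}
By symmetry it is enough to treat $e=(x',y)$. We have $\varphi x=\lambda x$ and $\varphi y=\lambda^{-1}y$. The number $\lambda$ is a simple eigenvalue of the pseudo-Anosov map $\varphi$ on $H^1(S;\RR)$, and all other eigenvalues have smaller absolute value \cite[Theorem~5.3]{McM}. On $R$ the map $\varphi$ has finite order. So the powers of $\lambda^{-1}\varphi$ tend to zero on the invariant hyperplane $E=\{u\in V:\langle\bar u,\bar y\rangle=0\}$.

Join $a$ to $e$ by the straight segment in the box. Rescale each of its points horizontally so that it has the same area as $a$. This gives a path in $\Mt$ from $a$ to a point of $He$, with periods $(x+u_\tau,y)$, where $u_\tau\in E$ and $0\leq\tau\leq1$. The element $\psi=\diag(\lambda^{-1},\lambda)\,\varphi$ of $H$ fixes $a$. Its $n$-th power sends our path to a path that starts at $a$ and has periods $(x+\lambda^{-n}\varphi^nu_\tau,y)$. These converge to $(x,y)$ uniformly in $\tau$. By uniqueness of path lifting, the paths eventually lie in the box and shrink to $a$. This proves \eqref{eq:stable}.

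Now let $Z^\circ$ be the interior of $Z$, and consider a box that meets $Z^\circ$. It contains a hyperbolic point $a=(x,y)$ of $Z^\circ$. Let $b=(x',y')$ be any hyperbolic point of the box, and put $e=(x',y)$. By \eqref{eq:stable}, both $a$ and $b$ lie in $\overline{He}$. The first fact gives $e\in Z^\circ$, and the second then gives $b\in Z$. So the whole box lies in $Z$. It follows that $Z^\circ$ is closed, and $\Mt$ is connected.
\end{proof}

\begin{lem}\label{lem:dense}
Let $H$ be as in Lemma~\ref{lem:hopf}, and let $U\subseteq\Mt$ be open and non-empty. There is a finite union $\MM'$ of orbit closures properly contained in $\MM$ such that every lift of every surface in $\MM\setminus\MM'$ lies in $H\cdot U$.
\end{lem}

\begin{proof}
The set $Z=\Mt\setminus H\cdot U$ is closed and $H$-invariant, and it is nowhere dense by Lemma~\ref{lem:hopf}. Its image $\MM'$ in $\MM$ is invariant, and it is closed because $\Mt/\Pi'\to\MM$ is proper.

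The preimage of $\MM'$ in $\Mt$ is the union of the countably many closed sets $\varphi Z\cap\Mt$, where $\varphi$ runs through the mapping class group. Each of them is nowhere dense: for $\varphi\in\Pi$ because $Z$ is, and otherwise because $\varphi\Mt$ is a different sheet. By Baire's theorem $\MM'\neq\MM$. Now apply (F1).
\end{proof}

We turn to the congruence conditions. Put $V_\ZZ=V\cap H^1(S,\Sigma;\ZZ)$ and
\[
V_p=V_\ZZ\otimes\ZZ_p,\qquad R_p=(R\cap V_\ZZ)\otimes\ZZ_p,\qquad W_p=V_p/R_p .
\]
We call a prime $p>4g$ \emph{good} for $\MM$ if the following three conditions hold.
\begin{itemize}
\item[(G1)] The intersection form on $W_p$ is unimodular.
\item[(G2)] As linear forms on $V_p/pV_p$, the $\gamma_i$ and $\beta_i$ span the dual space, and for each $i$ the forms $\gamma_i$ and $\beta_i$ are linearly independent.
\item[(G3)] The image of $\Pi_0$ is dense in the group $G(\ZZ_p)$ of automorphisms of $V_p$ which are trivial on $R_p$ and symplectic on $W_p$.
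\end{itemize}

All but finitely many primes are good. For (G1) this holds because $W$ is symplectic, and for (G2) it follows from Lemma~\ref{lem:reference}. For (G3) we use Nori's strong approximation theorem \cite[Theorem~5.4]{Nori}. It says that a finitely generated Zariski dense group of integral matrices in a connected, simply connected, perfect algebraic group over $\QQ$ is dense in the $\ZZ_p$-points for almost all $p$. The group $G$ is of this type. By (F3) the image of $\Pi_0$ is Zariski dense in $G$, and as $G$ is perfect, so is a finitely generated subgroup of it.

Let $p$ be good, and let $(x,y)$ be the periods of a lift of a normalised origami $X\in\MM$. The map $(\bar x,\bar y)\colon H_1(S;\ZZ)\to\ZZ^2$ is onto. By (G1), $W_p$ is a direct summand of $H^1(S;\ZZ_p)$. Hence $\bar x$ and $\bar y$ lie in $W_p$, are linearly independent modulo $p$, and satisfy $\langle\bar x,\bar y\rangle=d(X)$. The classes $x$ and $y$ themselves lie in $V_p+R_p\otimes\QQ_p$. The number $\nu_p(t(X))$ is the least $e\geq0$ with $p^ex,\,p^ey\in V_p$.

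\begin{prop}\label{prop:approx}
Let $p$ be good for $\MM$, let $k\geq1$, and let $U\subseteq\Mt$ be open and non-empty. There is a finite union $\MM'$ of orbit closures properly contained in $\MM$ with the following property.

Let $X\in\MM\setminus\MM'$ be a normalised origami, and let $(x,y)$ be the periods of a lift of $X$. Suppose that $x'\in x+V_p$ and $y'\in y+V_p$ are such that $\bar x',\bar y'$ are linearly independent modulo $p$ and $\langle\bar x',\bar y'\rangle=d(X)$. Then $X$ has a lift in $\GLp\cdot U$ whose periods are congruent to $(x',y')$ modulo $p^kV_p$.
\end{prop}

\begin{proof}
Let $\Pi'$ be the kernel of the action of $\Pi_0$ on $V_p/p^kV_p$, and take $\MM'$ from Lemma~\ref{lem:dense}.

The group $G(\ZZ_p)$ is trivial on $R_p\otimes\QQ_p$. It therefore preserves the cosets $x+V_p$ and $y+V_p$, and its action on them modulo $p^kV_p$ factors through its action on $V_p/p^kV_p$.

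Each of the pairs $(\bar x,\bar y)$ and $(\bar x',\bar y')$ is a basis of a direct summand of $W_p$, and they have the same intersection number. By Witt's theorem over $\ZZ_p$, an element of $\Sp(W_p)$ sends the first pair to the second. Lift it to $G(\ZZ_p)$. The image of $(x,y)$ then differs from $(x',y')$ by an element of $R_p^2$, and this difference can be removed by an element of $\Hom(W_p,R_p)$. So $(x',y')$ lies in the $G(\ZZ_p)$-orbit of $(x,y)$.

By (G3), $X$ has a lift with the required periods modulo $p^kV_p$. By Lemma~\ref{lem:dense}, an element of $\Pi'$ moves this lift into $\GLp\cdot U$, and it preserves the congruence.
\end{proof}

\section{Origamis of large degree}

The degree enters the argument only through the following observation.

\begin{lem}\label{lem:generic}
Let $X_n$ be normalised origamis of genus $g$ with $d(X_n)\to\infty$. After passing to a subsequence, they lie in an arithmetic orbit closure $\MM$ of rank at least two, and each orbit closure properly contained in $\MM$ contains only finitely many of them.
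\end{lem}

\begin{proof}
By (F1), some orbit closure contains infinitely many $X_n$. Take one of least dimension. If its rank were one, the classes $\bar x,\bar y$ of a lift of $X_n$ would form a basis of the lattice $W\cap H^1(S;\ZZ)$. Then $d(X_n)=\langle\bar x,\bar y\rangle$ would not depend on $n$.
\end{proof}

By (F2) we can choose $p_0(g)$ such that all primes $p>p_0(g)$ are good for all arithmetic orbit closures of rank at least two in genus $g$.

\begin{thm}\label{thm:level}
If $p>p_0(g)$ is prime and $k\geq1$, then every normalised origami $X$ of genus $g$ and sufficiently large degree satisfies $\nu_p(\ell(X))\geq\nu_p(t(X))+k$.
\end{thm}

\begin{proof}
Suppose there are counterexamples $X_n$ with $d(X_n)\to\infty$, and let $\MM$ be as in Lemma~\ref{lem:generic}. Apply Proposition~\ref{prop:approx} with exponent $k+1$ and with the interior of $U_*$. One of the counterexamples, say $X$, lies outside $\MM'$. Let $(x,y)$ be the periods of a lift, and put $e=\nu_p(t(X))$. By (G1) there are $f_i\in W_p$ with $u(\gamma_i)=\langle\bar u,f_i\rangle$ for all $u\in V_p$. They are non-zero modulo $p$ by (G2).

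We first find an index $i$ and a class $x'\in x+V_p$ such that
\begin{equation}\label{eq:xprime}
x'(\gamma_i)=0,\qquad \nu_p(x'(\beta_i))=-e,\qquad \bar x'\text{ and }f_i\text{ are linearly independent modulo }p.
\end{equation}
Note that the kernel of $\gamma_i$ on $W_p$ has rank $2r-1\geq3$.

Suppose that $e\geq1$. After rotating $X$ by a right angle if necessary, $p^ex$ is non-zero in $V_p/pV_p$. It vanishes modulo $p$ on all $\gamma_i$, because $\bar x\in W_p$. By (G2) there is an $i$ for which $p^ex(\beta_i)$ is a unit. The second condition in \eqref{eq:xprime} then holds for every $x'\in x+V_p$. Since $\bar x'\in W_p$ can be chosen freely, the other two can be satisfied as well.

Suppose that $e=0$, and take $i=1$. In the kernel of $\gamma_1$ on $V_p/pV_p$, each of the conditions $u(\beta_1)=0$ and $\bar u\in\FF_pf_1$ defines a proper subspace. Choose a vector outside both, and lift it to the kernel of $\gamma_1$ on $V_p$. This lift satisfies \eqref{eq:xprime}.

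By \eqref{eq:xprime} and (G1), there is a class $y'\in y+V_p$ with
\[
\langle\bar x',\bar y'\rangle=d(X),\qquad \langle\bar y',f_i\rangle=p^k .
\]
Adding $f_i$ to $\bar y'$ preserves both equations. So we may assume that $\bar x'$ and $\bar y'$ are linearly independent modulo $p$.

Proposition~\ref{prop:approx} and Lemma~\ref{lem:reference}~i) now show that $X$ carries a pair $(c,v)$ with $c\equiv(0,p^k)$ modulo $p^{k+1}$, where the first coordinate of $v$ has valuation $-e$ and the second has valuation at least $-e$. In the notation of Lemma~\ref{lem:twist} we get $\nu_p(w)=k$ and $\nu_p(\det(c,v))=k-e$, hence $\nu_p(m)=-k-e$. By part ii) of that lemma $\nu_p(\ell(X))\geq k+e$, so $X$ is not a counterexample after all.
\end{proof}

We can now verify the hypotheses of the criterion.

\begin{thm}\label{thm:main}
For every $g\geq2$ there is a number $D(g)$ such that every origami $X$ of genus $g$ for which $\pm\Gamma(X)$ is a congruence group has degree at most $D(g)$. In particular, only finitely many primitive origamis of genus $g$ have a congruence Veech group.
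\end{thm}

\begin{proof}
Suppose that $X_n$ are normalised origamis of genus $g$ with $d(X_n)\to\infty$ and that all $\pm\Gamma(X_n)$ are congruence groups. We make the following choices, in this order:
\begin{itemize}
\item an orbit closure $\MM$ as in Lemma~\ref{lem:generic};
\item a neighbourhood $U$ and a number $B$ as in Proposition~\ref{prop:rigid};
\item a prime $p>\max(B,p_0(g))$;
\item a set $\MM'$ as in Proposition~\ref{prop:approx}, for $p$, $U$ and $k=1$;
\item an index $n$ with $X_n\in\MM\setminus\MM'$ and $\nu_p(\ell(X_n))>\nu_p(t(X_n))$, which exists by Theorem~\ref{thm:level}.
\end{itemize}
Let $X$ be any surface in $\SL(2,\ZZ)\cdot X_n$, and put $d=d(X)$. Then $X\in\MM\setminus\MM'$. We construct pairs on $X$ that satisfy A) and B).

Let $L$ be the common kernel of $\gamma_1,\dots,\gamma_s$ in the symplectic space $W_p/pW_p$. By Lemma~\ref{lem:reference}~ii) we have $\dim L\geq r\geq2$. The kernels of the individual $\gamma_i$ and the orthogonal complement $L^\perp$ are $s+1<p$ proper subspaces. So there is a vector $x_0$ outside all of them.

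The form $\langle x_0,\cdot\rangle$ is non-zero on $L$. Hence there is a non-zero $y_0\in L$ with $\langle x_0,y_0\rangle=d$ in $\FF_p$. If $p$ divides $d$, this uses $\dim L\geq2$. As $x_0\notin L$, the vectors $x_0$ and $y_0$ are linearly independent. By (G1) they lift to $\bar x',\bar y'\in W_p$ with $\langle\bar x',\bar y'\rangle=d$.

By Proposition~\ref{prop:approx}, $X$ has a lift $\widetilde X$ such that $A\widetilde X\in U$ for some $A\in\GLp$ and such that
\[
\hol_{\widetilde X}(\gamma_i)\equiv(x_0(\gamma_i),\,0)\not\equiv(0,0)\pmod p\qquad\text{for all }i.
\]
By Lemma~\ref{lem:reference}~i), $X$ carries the pairs $(\hol_{\widetilde X}(\gamma_i),\hol_{\widetilde X}(\beta_i))$, and they satisfy A). If a surface $Y\in\SL(2,\ZZ)\cdot X_n$ carries all of them, then $AY\in\mathcal Y(A\widetilde X)$. By Proposition~\ref{prop:rigid} there are at most $B<p$ such surfaces, so B) holds too. Theorem~\ref{thm:criterion} shows that $\pm\Gamma(X_n)$ is not a congruence group. This contradiction proves the first statement.

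The degree of a primitive origami is its number of squares, and there are only finitely many origamis with at most $D(g)$ squares. This gives the second statement.
\end{proof}

We end with two consequences. The second one restricts the Teichm\"uller curves that can be congruence modular curves.

\begin{cor}
Let $g\geq2$.
\begin{itemize}
\item[i)] Only finitely many reduced origamis in $\HHH_g(2g-2)$ have a congruence Veech group.
\item[ii)] Let $X$ be any translation surface of genus $g$. Suppose that the image of $\Gamma(X)$ in $\PSL(2,\RR)$ is conjugate to the image of a congruence subgroup of $\SL(2,\ZZ)$. Then $X$ is a branched cover of a torus of degree at most $D(g)$.
\end{itemize}
\end{cor}

\begin{proof}
In $\HHH_g(2g-2)$ all saddle connections are closed, so reduced origamis are primitive. This gives i).

In ii), the theorem of Gutkin and Judge \cite{GJ} allows us to assume that $X$ is a normalised origami. The conjugating element then commensurates $\PSL(2,\ZZ)$, so it is represented by a rational matrix. Thus $\pm\Gamma(X)$ is a congruence group, and Theorem~\ref{thm:main} applies.
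\end{proof}

\end{document}
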